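\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Ainv}{\mathcal{A}^{\mathrm{inv}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
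\newcommand{\bfm}{\mathbf{m}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Universality of semisimplifications]{On universality of semisimplifications of modular representation categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group and $\kk$ an algebraically closed field of odd characteristic $p$. Etingof and Ostrik showed that the semisimplification of $\Rep_\kk G$ depends only on the normalizer of a Sylow $p$-subgroup. We show that, as soon as this subgroup is not cyclic, the finitely generated tensor subcategories of the semisimplification do not depend on $G$ at all, and we determine them: they are all the finitely generated semisimple symmetric tensor categories of moderate growth. Moreover, the whole semisimplification for any finite group, finite group scheme or reductive group embeds into that for $G$, for instance into that for $\ZZ/p\times \ZZ/p$. As an application, we show that Benson's conjecture on tensor squares in characteristic $3$ fails for every non-cyclic $3$-group.
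\end{abstract}

\maketitle

\section{Introduction}

Barrett and Westbury \cite{BW} attached to a spherical tensor category $\cC$ a semisimple tensor category $\overline{\cC}$, its {\it semisimplification}. It is obtained by killing the {\it negligible} morphisms, which form the kernel of the trace pairing. Let $G$ be a finite group and $\Rep G$ its category of finite dimensional representations over an algebraically closed field $\kk$ of characteristic $p$. The simple objects of $\overline{\Rep G}$ are the indecomposable modules of dimension prime to $p$. Thus $\overline{\Rep G}$ records how tensor products decompose when summands of dimension divisible by $p$ are discarded.

The basic structure theorem is due to Etingof and Ostrik \cite[Theorem 4.2]{EO}: if $P\subset G$ is a Sylow $p$-subgroup, then $\overline{\Rep G}\cong \overline{\Rep N_G(P)}$. It gives no information when $G=P$, and for odd $p$ and non-cyclic $P$ the indecomposable modules cannot be classified. For this reason it was proposed in \cite{EO} to study the tensor subcategories of $\overline{\Rep G}$ generated by one object, and in particular those which are fusion categories.

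The main general result obtained since is a constraint on these subcategories. They have moderate growth, so by a theorem of Coulembier, Etingof and Ostrik \cite{CEO1} they are representation categories of linearly reductive group schemes in the Verlinde category $\Ver_p$. The semisimplification for cyclic $p$-groups is computed in \cite{CEO2}, and a partial analog of the normalizer theorem for supergroups is proved in \cite{ESS}. For $p$-groups, further constraints were expected. Benson \cite{B2} made precise conjectures for $p=2$ and $p=3$, which are restated in categorical terms in \cite[Section 8]{CEO1} and \cite[Subsection 5.2]{EK}. In the direction of constructing examples, Vashaw and Zhang \cite{VZ} found an infinite family of representations of graded analogs of abelian $3$-groups of rank two, each generating a category which contains the reduction modulo $3$ of $\Rep S_3$.

In this paper we show that for odd $p$ there are no further constraints. Namely, if $P$ is not cyclic, then {\it every finitely generated semisimple symmetric tensor category of moderate growth is a tensor subcategory of $\overline{\Rep G}$}. Moreover, $\overline{\Rep G}$ contains the whole category $\overline{\Rep H}$ for every finite group $H$. So if one asks for an embedding rather than an equivalence, the normalizer in the theorem of Etingof and Ostrik may be replaced by the single group $(\ZZ/p)^2$. Both statements are false for cyclic $P$, and also for $p=2$ and $G=(\ZZ/2)^2$. We do not settle Benson's conjectures for $p=2$.

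The idea of the proof is borrowed from Harbater's solution of the inverse Galois problem by patching \cite{H}. Given a point $y$ of the projective cohomological variety of $G$, we construct a self-dual module which is isomorphic to the trivial module away from $y$, but not at $y$. It plays the role of the sign character of a group $\ZZ/2$ placed at $y$. By gluing such modules at several points, we realize representations of a free product of groups of order $2$. The gluing technique is that of Balmer and Favi \cite{BF}; it was applied to endotrivial modules in \cite{BBC}. A wreath product then takes us from involutions to arbitrary generators, and thickened points account for infinitesimal group schemes.

Section 2 collects the known results that we use.

In Section 3 we introduce subquotients of monoidal categories and reduce the problem to categories of objects equipped with involutions and gradings.

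In Section 4 we state the main result, Theorem \ref{main}, and prove it by patching.

In Section 5 we give applications to objects of finite type, to invertible objects, and to Benson's conjecture in characteristic $3$.

\section{Preliminaries}

\subsection{Conventions and known results}
Throughout, $\kk$ is an algebraically closed field of characteristic $p>2$. Categories and functors are $\kk$-linear, monoidal categories and functors are symmetric, and representations are finite dimensional. Tensor categories are as in \cite{EGNO}, and tensor subcategories are full. A tensor category is {\it finitely generated} if it is generated by one object under sums, tensor products, duals and subquotients. It has {\it moderate growth} if for each object $V$ the length of $V^{\ot n}$ grows at most exponentially. The category $\overline{\Rep G}$ has moderate growth, since $M^{\ot n}$ has at most $(\dim_\kk M)^n$ indecomposable summands. We write $\overline M$ for the image of $M$ in $\overline{\Rep G}$.

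\begin{theorem}[{\cite[Theorem 4.2]{EO}}]\label{eo}
Let $P$ be a Sylow $p$-subgroup of a finite group $G$. Then restriction induces an equivalence $\overline{\Rep G}\cong\overline{\Rep N_G(P)}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CEO1}}]\label{ceo}
A semisimple symmetric tensor category of moderate growth admits a symmetric tensor functor to $\Ver_p$.
\end{theorem}

\subsection{The Verlinde category and the stable category of $\ZZ/p$}\label{verl}
Let $C=\ZZ/p$, and let $\cS$ be the stable category of $C$-modules. Thus $\Hom_\cS(\be,N)$ is the Tate cohomology group $\widehat H^0(C,N)$. The modules with trivial action form a full subcategory $\Vect\subset\cS$.

Identify $C$ with the group of upper unitriangular matrices in $SL(2,\FF_p)$, and let $L_j=\Sym^{j-1}\kk^2$ for $1\le j\le p-1$. The category $\Ver_p$ is the quotient of the category of tilting $SL(2)$-modules by the morphisms which factor through sums of indecomposable tilting modules other than $L_1,\dots,L_{p-1}$. Such sums are projective over $C$, so restriction gives a monoidal functor $R:\Ver_p\to\cS$. Its composition with the semisimplification functor $\mathbf S:\cS\to\overline{\Rep C}$ is an equivalence, see \cite{O}. We use it to identify $\overline{\Rep C}$ with $\Ver_p$. We will also use that $\Sym^nL_j=0$ in $\Ver_p$ for $j\ge2$ and $n\ge p$, see \cite{EOV}.

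\subsection{Localization and gluing}\label{gluing}
Let $G$ be a finite group and let $\PP_G$ be the reduced scheme underlying $\Proj H^{\rm ev}(G,\kk)$. Each $G$-module $M$ has a support, which is a closed subset of $\PP_G$. The support of a tensor product is the intersection of the supports, and the support of the restriction of $M$ to a subgroup is the preimage of the support of $M$; see \cite[Chapter 5]{B1}.

For an open set $U\subset\PP_G$, let $\cT(U)$ be the idempotent completion of the Verdier quotient of the stable category of $G$ by the modules supported outside $U$. It is a rigid tensor triangulated category, and $\cT(\PP_G)$ is the stable category itself. We call morphisms in $\cT(U)$ morphisms {\it over $U$} and denote their spaces by $\Hom_U$. Restriction to a subgroup takes morphisms over $U$ to morphisms over the preimage of $U$. We need three facts.

\begin{enumerate}
\item[(a)] If $\zeta\in H^{\rm ev}(G,\kk)$ is homogeneous of positive degree and $U=\{\zeta\ne0\}$, then $\Hom_U(\be,M[j])$ is the degree $j$ part of $H^*(G,M)[\zeta^{-1}]$.
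\item[(b)] Two morphisms over $U_1$ and $U_2$ which agree over $U_1\cap U_2$ are restrictions of a morphism over $U_1\cup U_2$.
\item[(c)] Let $\PP_G=U_1\cup U_2$, let $M_i\in\cT(U_i)$, and let $\sigma:M_1\to M_2$ be an isomorphism over $U_1\cap U_2$. Then there are a $G$-module $M$ and isomorphisms $\sigma_i:M\to M_i$ over $U_i$ such that $\sigma\sigma_1=\sigma_2$ over $U_1\cap U_2$.
\end{enumerate}
Fact (a) follows from \cite[Section 3]{Ba} and the classification of thick tensor ideals in \cite{BCR}. Facts (b) and (c) are the Mayer--Vietoris theorem for morphisms and the theorem on gluing of two objects from \cite{BF}. No uniqueness will be needed in (b) or (c).

\section{General results on subquotients of monoidal categories}

\subsection{Compatibility of subquotients with semisimplification}

\begin{definition} Let $\cC,\cD$ be rigid monoidal categories. We say that $\cD$ is a {\it subquotient} of $\cC$, and write $\cD\preceq\cC$, if there are a rigid monoidal category $\cM$ (not necessarily having direct sums), a fully faithful monoidal functor $\cM\to\cC$, and a full essentially surjective monoidal functor $\cM\to\cD$.
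\end{definition}

For instance, $\cD\preceq \cC$ if there is a fully faithful monoidal functor $\cD\to \cC$.

\begin{lemma}\label{subq}
(i) The relation $\preceq$ is transitive.

(ii) If $\cC,\cD$ are tensor categories and $\cD\preceq\cC$, then $\overline{\cD}$ is equivalent to a tensor subcategory of $\overline{\cC}$.
\end{lemma}

\begin{proof}
(i) Suppose we are given functors $\cC\leftarrow\cM\to\cD\leftarrow\cM'\to\cE$ as in the definition. Take the full subcategory of $\cM$ of objects whose images in $\cD$ lie in the essential image of $\cM'$. It is closed under tensor products and duals. It has a full essentially surjective monoidal functor to $\cM'$, and hence to $\cE$.

(ii) The functors $\cM\to\cC$ and $\cM\to\cD$ are full and preserve traces. So a morphism of $\cM$ is negligible in $\cC$ if and only if it is negligible in $\cD$. The quotient of $\cM$ by such morphisms is therefore equivalent to $\overline{\cD}$ and maps fully faithfully to $\overline{\cC}$.
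\end{proof}

\subsection{Reduction to involutions}
Let $\cB$ be $\Vect$ or $\cS$. A {\it grading} of $N\in\cB$ is a family of orthogonal idempotents $e_d\in\End(N)$, $d\in\ZZ$, almost all zero, whose sum is $1$.

\begin{definition} Let $\bfm=(m_1,\dots,m_n)$ be a list of positive integers and let $l\ge0$. An object $X$ of the category $\cA(\cB,\bfm,l)$ is an object $N\in\cB$ equipped with $l$ gradings and with invertible elements
$$
\gamma_i\in\End(N)\ot\kk[t]/(t^{m_i}),\qquad 1\le i\le n.
$$
No relations among these data are imposed. Morphisms are morphisms in $\cB$ which preserve the gradings and commute with all $\gamma_i$. We denote by $\Ainv(\cB,\bfm,l)$ the full subcategory where $\gamma_i^2=1$ for all $i$.
\end{definition}

These are rigid monoidal categories: on a tensor product the $\gamma_i$ act diagonally and degrees add. The space $\Hom(\be,X)$ consists of those $v\in\Hom_\cB(\be,N)$ which are fixed by all $\gamma_i$ and have degree $0$ for all the gradings. For $\bfm=(1,\dots,1)$, the categories $\cA(\Vect,\bfm,0)$ and $\Ainv(\Vect,\bfm,0)$ are the representation categories of a free group and of $\ZZ/2*\dots*\ZZ/2$.

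The proof of the next proposition is a variant of the Brauer construction for permutation modules.

\begin{proposition}\label{wreath}
One has $\cA(\cB,\bfm,l)\preceq\Ainv(\cB,\bfm',l)$, where $\bfm'$ is obtained from $\bfm$ by appending $p$ entries equal to $1$.
\end{proposition}

\begin{proof}
Let $\Omega=\{0,1,\dots,p\}$. Given $X\in\cA(\cB,\bfm,l)$ with underlying object $N$, define $\widetilde X\in\Ainv(\cB,\bfm',l)$ to be $N^{\oplus\Omega}$, with the direct sum gradings and the following involutions. For $i\le n$, the involution $s_i$ acts by
$\left(\begin{smallmatrix}0&\gamma_i\\ \gamma_i^{-1}&0\end{smallmatrix}\right)$
on the summands numbered $0,1$, and by the identity on the others. The remaining $p$ involutions permute the summands by the transpositions $(0\,1),(1\,2),\dots,(p-1\ \,p)$. Note that
$$
d_i:=s_i\circ(0\,1)=\diag(\gamma_i,\gamma_i^{-1},1,\dots,1).
$$

Let $\cM$ be the category whose objects are finite sequences $(X_1,\dots,X_a)$, with morphisms those between the corresponding objects $\widetilde X_1\ot\dots\ot\widetilde X_a$. It is monoidal under concatenation, and it is rigid because $\widetilde X^*\cong\widetilde{X^*}$. A morphism $(X_1,\dots,X_a)\to(X'_1,\dots,X'_b)$ is a matrix $(f_{\mu\nu})$, $\mu\in\Omega^b$, $\nu\in\Omega^a$, of grading-preserving morphisms $\bigotimes N_i\to\bigotimes N_i'$ in $\cB$, which is invariant under permutations of $\Omega$ and commutes with all $d_i$.

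Write $0$ for the index $(0,\dots,0)$, and set
$$
F(X_1,\dots,X_a)=X_1\ot\dots\ot X_a,\qquad F(f)=f_{00}.
$$
As $f$ commutes with $d_i$, the entry $f_{00}$ commutes with $\gamma_i$. In the sum $(gf)_{00}=\sum_{\mu\in\Omega^b}g_{0\mu}f_{\mu0}$, the terms are constant along the orbits of the cycle $(1\,2\,\dots\,p)$. All these orbits except $\{0\}$ have $p$ elements, so $(gf)_{00}=g_{00}f_{00}$. Thus $F$ is a functor $\cM\to\cA(\cB,\bfm,l)$. It is clearly monoidal and surjective on objects.

Finally, let $h:\bigotimes X_i\to\bigotimes X_i'$ be a morphism. Take the matrix which has $h$ in the positions $\mu=(j,\dots,j)$, $\nu=(j,\dots,j)$, $j\in\Omega$, and zero elsewhere. It is a morphism of $\cM$ whose image is $h$. So $F$ is full.
\end{proof}

\subsection{Generators of group schemes}

\begin{lemma}\label{gens}
Let $H$ be an affine group scheme of finite type over $\kk$ such that the identity component of $H_\red$ is generated by tori. Then there are finitely many points $h_i\in H(\kk[t]/(t^{m_i}))$ and finitely many cocharacters of $H$ such that, in any representation, a vector fixed by all of them is fixed by $H$. In particular, $\Rep H$ is a full monoidal subcategory of some $\cA(\Vect,\bfm,l)$.
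\end{lemma}

\begin{proof}
The group $H_\red$ is generated by finitely many cocharacters and $\kk$-points. For a sufficiently high Frobenius kernel $K\subset H$ the quotient $H/K$ is smooth, so $H=K\cdot H_\red$. By \cite[Section 14.4]{W}, the scheme $K$ is isomorphic to $\prod_i\Spec\kk[t]/(t^{m_i})$. Let $h_i$ be the inclusions of the factors. Their product in $K$ is a morphism $\prod_i\Spec\kk[t]/(t^{m_i})\to K$ which is bijective on tangent spaces. Hence it is a closed embedding, and it is an isomorphism since the lengths agree. So the $h_i$ generate $K$.
\end{proof}

\subsection{Semisimple categories of moderate growth}
Let $\cD$ be a finitely generated semisimple symmetric tensor category of moderate growth. The purpose of this subsection is to prove the following.

\begin{proposition}\label{semis}
One has $\cD\preceq\cA(\cS,\bfm,l)$ for some $\bfm$ and $l$.
\end{proposition}

Let $\omega:\cD\to\Ver_p$ be given by Theorem \ref{ceo}, and let $H$ be the affine group scheme in $\Ver_p$ of tensor automorphisms of $\omega$, see \cite[Section 8]{D}. Its Hopf algebra is
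$$
O=\bigoplus_V\omega(V)^*\ot\omega(V),
$$
where $V$ runs over the simple objects of $\cD$. For a commutative ind-algebra $A$ in $\Ver_p$, the group $H(A)$ of algebra homomorphisms $O\to A$ acts on $A\ot\omega(V)$, naturally in $V\in \cD$ and compatibly with tensor products.

Since $\cD$ is finitely generated, $O$ is a quotient of $\Sym(Z_1)\ot\Sym(Z_2)$, where $Z_1\in\Vect$ and $Z_2\in\Ver_p$ has no summands $\be$. The algebra $\Sym(Z_2)$ has finite length. Let $J\subset O$ be the ideal generated by all simple subobjects other than $\be$. It is generated by the image of $Z_2$, so it is nilpotent. The ordinary algebra $O/J$ defines an affine group scheme $H_0$ of finite type over $\kk$, which has the same points as $H$ in ordinary algebras. Let $\fm\subset O$ be the augmentation ideal, and write $Y:=\fm/\fm^2=\bigoplus_\alpha Y_\alpha$ with $Y_\alpha$ simple.

The next lemma is essentially known; compare \cite[Section 8]{CEO1} for (i) and the theory of Harish-Chandra pairs \cite{V} for (ii). We include a direct argument.

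\begin{lemma}\label{hc}
(i) The identity component of $(H_0)_\red$ is a torus.

(ii) Suppose that $v\in\Hom(\be,\omega(V))$ is fixed by $H_0$ and by the tautological point of $H(O/\fm^2)$. Then $v\in\omega(\Hom_\cD(\be,V))$.
\end{lemma}

\begin{proof}
(i) Let $O_1=\Hom(\be,O)$. For $x\in O_1$, the coproduct $\Delta(x)$ is the sum of an element of $O_1\ot O_1$ and of elements which factor through subobjects $L_j\ot L_j\subset O\ot O$ with $j\ge2$. The latter have zero $p$-th power, since $\Sym^pL_j=0$. So for a power $q>1$ of $p$, the set $B=\{x^q: x\in O_1\}$ is an ordinary Hopf subalgebra of $O$. The surjection from $O_1$ to the coordinate ring of $(H_0)_\red$ has nilpotent kernel. Hence for large $q$ the algebra $B$ maps isomorphically onto the subring of $q$-th powers, and $\Spec B$ is a Frobenius twist of $(H_0)_\red$.

The projection of $O$ to the summand $V=\be$ is an invariant integral taking the value $1$ at $1$. It restricts to such an integral on $B$. So $\Spec B$ is linearly reductive, and (i) follows from Nagata's theorem \cite{N}.

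(ii) Let $g\in H(O)$ be the tautological point, and put
$$
f=gv-v\in\Hom(\be,O\ot\omega(V)).
$$
It suffices to show that $f=0$. Indeed, we may assume that $V$ is simple. Then the coefficients of $gv$ lie in the summand of $O$ labeled by $V$, so $f=0$ forces $V=\be$ or $v=0$. Since $v$ is fixed by $H_0$, the morphism $f$ lands in $J\ot\omega(V)$.

Fix $n\ge2$ and let $A=O/\fm^n$. For an $A$-module $M$, derivations $\partial:O\to M$ correspond to points $g+\partial$ of $H$ in the square zero extension $A\oplus M$. These are the points $gh$ with
$$
h\in\ker\big(H(A\oplus M)\to H(A)\big)=\Hom(Y,M).
$$
Every such $h$ factors through $O/\fm^2$, so it fixes $v$. Therefore every derivation kills $f$.

We also see that the functor $M\mapsto\Der(O,M)$ is exact. Choose a splitting $Y\to\fm$. Restriction along it is a morphism of exact functors $\Der(O,M)\to\Hom(Y,M)$. It is bijective when $\fm M=0$, hence always. So for each $\alpha$ with $Y_\alpha\ne\be$ there is a derivation $\partial_\alpha:O\to A$ which is the natural map on $Y_\alpha$ and vanishes on the other summands of $Y$. It preserves $\fm$, so it descends to $A$.

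Now $A$ is a quotient of $\bigotimes_\alpha\Sym(Y_\alpha)$, and $\partial_\alpha$ acts by the degree in $Y_\alpha$, which is less than $p$. Thus $A$ is the direct sum of the joint eigenobjects of the $\partial_\alpha$, and the sum of those with nonzero joint eigenvalue is the ideal generated by the $Y_\alpha\ne\be$. This ideal is the image of $J$. Since $f$ is killed by all $\partial_\alpha$, we conclude that $f=0$ modulo $\fm^n$.

As $v$ is fixed by $H(\kk)=H_0(\kk)$, translation shows that $f$ vanishes modulo every power of the ideal of every $\kk$-point of $H$. Hence $f$ vanishes modulo $\fn^nO$ for all $n$ and all maximal ideals $\fn\subset\Sym(Z_1)$, since $O/\fn^nO$ has finite length. But $\Hom(\be,O\ot\omega(V))$ is a finitely generated $\Sym(Z_1)$-module. So $f=0$ by Krull's intersection theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{semis}]
By Lemma \ref{hc}(i), we may choose points $h_i$ and cocharacters of $H_0$ as in Lemma \ref{gens}. They equip the objects $R\omega(V)\in\cS$ with operators and gradings.

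The tautological point of $H(O/\fm^2)$ acts as $1+\sum_\alpha D_\alpha$, where the morphisms $D_\alpha:\omega(V)\to Y_\alpha\ot\omega(V)$ are natural in $V$ and satisfy the Leibniz rule. If $Y_\alpha=L_j$, let $\varepsilon:L_j\to\kk$ be the coefficient of the lowest weight vector. It is $C$-invariant, so we may put
$$
D'_\alpha=(\varepsilon\ot1)\circ R(D_\alpha)\in\End_\cS(R\omega(V)).
$$
By the Leibniz rule, the operators $1+tD_\alpha'$ over $\kk[t]/(t^2)$ are compatible with tensor products. Adding them to the previous data, we obtain a monoidal functor $\Psi:\cD\to\cA(\cS,\bfm,l)$ lifting $R\omega$. We claim that
\begin{equation}\label{claim}
\mathbf S\big(\Hom(\be,\Psi(V))\big)=\omega\big(\Hom_\cD(\be,V)\big).
\end{equation}

The right side is clearly contained in the left side. Conversely, write $\omega(V)=\bigoplus_iV_i\ot L_i$ with vector spaces $V_i$. The space $L_i^C=\widehat H^0(C,L_i)$ is spanned by the highest weight vector, whose weight is $i-1$. So $\Hom_\cS(\be,R\omega(V))=\bigoplus_iV_i$, and $\mathbf S$ is the projection to $V_1$. Let $v=\sum_i v_i$ lie in $\Hom(\be,\Psi(V))$. The group scheme $H_0$ preserves each $V_i$, so it fixes $v_1$.

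Let $Y_\alpha=L_j$, and represent $D_\alpha$ by a homomorphism of $SL(2)$-modules. Then $D'_\alpha$ raises weights by $j-1$, so it maps $V_i$ to $V_{i+j-1}$. Hence $D'_\alpha v=0$ implies $D'_\alpha v_1=0$. Now $D_\alpha v_1$ may be viewed as an $SL(2)$-homomorphism $L_j^*\to\bigoplus_i V_i\ot L_i$, whose value at $\varepsilon$ is $D_\alpha'v_1$. Since $L_j^*$ is simple, $D_\alpha v_1=0$. So Lemma \ref{hc}(ii) applies to $v_1$, which proves \eqref{claim}.

Let $\cM$ have the same objects as $\cD$ and the morphism spaces $\Hom(\Psi(V),\Psi(V'))$. By rigidity and \eqref{claim}, the functor $\mathbf S$ maps these spaces onto $\omega(\Hom_\cD(V,V'))$. Since $\omega$ is faithful, we obtain a full monoidal functor $\cM\to\cD$ which is the identity on objects.
\end{proof}

\section{Semisimplification for finite groups with non-cyclic Sylow subgroup}

\subsection{The result}

\begin{theorem}\label{main}
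Let $\kk$ be algebraically closed of characteristic $p>2$, and let $G$ be a finite group whose Sylow $p$-subgroups are not cyclic.

(i) A finitely generated semisimple symmetric tensor category over $\kk$ is equivalent to a tensor subcategory of $\overline{\Rep G}$ if and only if it has moderate growth.

(ii) Let $H$ be a finite group. Then $\overline{\Rep H}$ is equivalent to a tensor subcategory of $\overline{\Rep G}$. The same holds if $H$ is a finitely generated group, a finite group scheme, or a reductive algebraic group.
\end{theorem}

All the equivalences are symmetric. In view of Section 3, what remains is to realize the categories $\Ainv$. We do this in Propositions \ref{patch} and \ref{patch2}, and conclude in Subsection \ref{final}.

\subsection{Reduced values}
Let $E=C\times E'$ be an elementary abelian $p$-group of rank $r\ge2$. We have
$$
H^*(E,\kk)=\kk[z,x_1,\dots,x_{r-1}]\ot\Lambda(u_0,u_1,\dots,u_{r-1}),
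$$
where $z,u_0$ come from $C$ and the other generators come from $E'$. So $\PP:=\PP_E$ is the projective space with coordinates $z,x_1,\dots,x_{r-1}$. Let $\Aff=\{z\ne0\}$, and let $o=(1:0:\dots:0)$ be the point corresponding to the subgroup $C$.

We regard $C$-modules as $E$-modules via the projection $E\to C$. The support of $\kk C$ is then $\{z=0\}$, so morphisms in $\cS$ define morphisms over $\Aff$. Let $y\in\Aff$ be a closed point with local ring $\cO_y$. The words {\it near $y$} will mean ``over some open neighborhood of $y$''. Let $\cS\ot\cO_y$ be the category with the same objects as $\cS$ and the morphism spaces $\Hom_\cS(N,N')\ot\cO_y$. By fact (a) of Subsection \ref{gluing}, its morphisms define morphisms near $y$.

For an $E$-module $M$, put $H^j_y(M)=\varinjlim_{U\ni y}\Hom_U(\be,M[j])$. If $N$ is a $C$-module, then by (a) and the K\"unneth formula
\begin{equation}\label{kun}
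H^*_y(N)=\widehat H^*(C,N)\ot\Lambda(u_1,\dots,u_{r-1})\ot\cO_y.
\end{equation}
In each degree this is a free $\cO_y$-module.

Consider the homomorphism of graded $\kk[z,x_1,\dots,x_{r-1}]$-modules
$$
H^{\rm ev}(E,N)\to\widehat H^0(C,N)\ot\kk[z,x_1,\dots,x_{r-1}]
$$
which kills all multiples of $u_1,\dots,u_{r-1}$ and maps $H^{2j}(C,N)$ canonically to $\widehat H^{2j}(C,N)=\widehat H^0(C,N)z^j$. By (a), it attaches to each $\phi\in\Hom_U(\be,N)$, for any open $U\subset \PP$, a regular function
$$
[\phi]:U\to\widehat H^0(C,N).
$$
We call it the {\it reduced value} of $\phi$. Taking reduced values commutes with homomorphisms of $C$-modules and with multiplication by regular functions. If $o\in U$, then $[\phi](o)\in\Hom_\cS(\be,N)$ is the restriction of $\phi$ to $C$.

\subsection{The local sign representation}\label{local}
Fix a closed point $y\in\Aff$ and an integer $m\ge1$. Choose independent linear forms $\xi_1,\dots,\xi_{r-1}$ vanishing at $y$, put $t_i=\xi_i/z$, and let
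$$
I=(t_1^m,t_2,\dots,t_{r-1})\subset\cO_y.
$$
We identify $\cO_y/I$ with $\kk[t]/(t^m)$ by $t_1\mapsto t$.

\begin{lemma}\label{sign}
There exist $E$-modules $a,b$, homomorphisms $\iota:b\to a$ and $c:b\to\be$, and a nondegenerate invariant form $\beta:a\ot a\to\be$ with the following properties.

(i) The maps $\iota,c$ are isomorphisms over $\PP\setminus y$, and $\beta\circ(\iota\ot\iota)=c\ot c$. We denote by $\theta$ the isomorphism $c\iota^{-1}:a\to\be$ over $\PP\setminus y$.

(ii) For each $h\in I$ there is $\phi\in H^0_y(a)$ with $\theta\phi=h$.

(iii) For each $C$-module $N$ and each $\phi\in H^0_y(N\ot a)$, the rational function $[(1\ot\theta)\phi]$ belongs to $\widehat H^0(C,N)\ot I$.
\end{lemma}

\begin{proof}
For $\xi\in H^d(E,\kk)$ we have a triangle $\be[-d]\xrightarrow{\xi}\be\to\Cone(\xi)$. Let $W$ be a module representing
$$
\Cone(\xi_1^m)\ot\Cone(\xi_2)\ot\dots\ot\Cone(\xi_{r-1}),
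$$
and let $w\in W^E$ represent the canonical morphism $\be\to W$. The support of $W$ is $\{y\}$. The sequence $t_1^m,t_2,\dots,t_{r-1}$ is regular on the module \eqref{kun}. So the long exact sequences of the cones show that $w$ induces an isomorphism
\begin{equation}\label{kos}
H^*_y(N)/IH^*_y(N)\cong H^*_y(N\ot W).
\end{equation}
In particular, $w\ne0$.

Let $a=W\oplus\kk e\oplus W^*$, with the symmetric form $\beta$ which pairs $W$ with $W^*$ and has $\beta(e,e)=1$. Let $\rho$ be the direct sum action of $E$ on $a$, with $e$ fixed. Define an operator $\nu$ on $a$ by
$$
\nu(\lambda)=\lambda(w)e\quad(\lambda\in W^*),\qquad \nu(e)=-w,\qquad\nu(W)=0.
$$
It commutes with $\rho(E)$, is skew-symmetric for $\beta$, and satisfies $\nu^3=0$. Let $u=u_1$, regarded as a homomorphism $E\to\FF_p$. We make $a$ into an $E$-module by twisting $\rho$ with Eichler transformations:
\begin{equation}\label{act}
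g\mapsto\rho(g)\big(1+u(g)\nu+\tfrac12u(g)^2\nu^2\big).
\end{equation}
This is an action which preserves $\beta$. Let $b$ be the submodule $W\oplus\kk e$, let $\iota$ be its inclusion, and let $c$ be the coefficient of $e$. Then $\ker c=W$ and $a/b=W^*$, so (i) holds.

By \eqref{act}, the class of the extension $0\to W\to b\to\be\to0$ is, up to sign, the product $uw$. So \eqref{kos} gives, for $\phi_0\in H^0_y(N)$,
\begin{equation}\label{lift}
\phi_0\text{ lifts to }H^0_y(N\ot b)\iff u\phi_0\in IH^1_y(N).
\end{equation}
Taking $N=\be$ and $\phi_0=h$, we get (ii).

Let us prove (iii). Let $\kappa:a\to W^*\to\be$ be the projection followed by evaluation at $w$. The $\cO_y$-module $H^0_y(N\ot W^*)$ is torsion, because $W^*$ is supported at $y$. Since $H^0_y(N)$ is free, it follows that $(1\ot\kappa)\phi=0$. The map $\kappa$ is surjective, and its kernel is the direct sum of the submodules $b$ and $w^\perp\subset W^*$. Hence $\phi=\phi_1+\phi_2$, where $\phi_1$ factors through $N\ot b$ and $\phi_2$ factors through $N\ot w^\perp$.

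The morphism $(1\ot\theta)\phi_1$ is the restriction of some $\phi_0\in H^0_y(N)$ which lifts to $H^0_y(N\ot b)$. In terms of \eqref{kun}, the function $[\phi_0]$ is the coefficient of the monomial $u_1$ in $u\phi_0$. So $[\phi_0]\in\widehat H^0(C,N)\ot I$ by \eqref{lift}.

To treat $\phi_2$, consider the projection $\pi:a\to a':=a/(W\oplus w^\perp)$. By \eqref{act}, there is an extension $0\to\be\xrightarrow{j}a'\to\be\to0$ with class $\pm u$, where $j(1)=\pi(e)$. We have $\pi\iota=jc$, so $\pi=j\theta$ over $\PP\setminus y$. Since $\pi$ kills $w^\perp$, the morphism $(1\ot\theta)\phi_2$ is killed by $1\ot j$. By the long exact sequence of the extension, it is a multiple of $u$. So its reduced value is zero, and (iii) follows.
\end{proof}

\begin{remark}\label{pair}
By (i), $\beta=\theta\ot\theta$ over $\PP\setminus y$. Hence the copairing $\beta':\be\to a\ot a$ of $\beta$ equals $(\theta\ot\theta)^{-1}$ there. Similarly, let us identify $b$ and $b^*$ with $\be$ over $\PP\setminus y$ by means of $c$ and $c^\vee:=(c^*)^{-1}$. Then the evaluation and coevaluation maps of $b$ become identities.
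\end{remark}

\subsection{The case of the group $(\ZZ/p)^3$}

\begin{proposition}\label{patch}
For all $\bfm$ and $l$, one has $\Ainv(\cS,\bfm,l)\preceq\Rep\,(\ZZ/p)^3$.
\end{proposition}

\begin{proof}
Let $r=3$. Choose distinct closed points $y_1,\dots,y_n$ and $y_1^\pm,\dots,y_l^\pm$ in $\Aff\setminus o$, and let $U\subset\PP$ be their complement. At each of these points apply Lemma \ref{sign}, with $m=m_i$ at $y_i$ and $m=1$ at $y_j^\pm$. The symbols $a,b,c,\theta,I$ will refer to the point under discussion.

Let $X\in\Ainv(\cS,\bfm,l)$ have underlying $C$-module $N$ and involutions $s_1,\dots,s_n$. By a {\it model} of $X$ we mean an $E$-module $M$ with an isomorphism $\tau:M\to N$ over $U$ which satisfies the following two conditions. In them $(N_\alpha)$ is a finite family of $C$-modules, $n_\alpha,n_\alpha'$ are nonnegative integers, and the formulas for $\tau$ are required to hold over a punctured neighborhood of the point.

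\begin{enumerate}
\item[(M1)] Near each $y_i$ there is an isomorphism $M\cong\bigoplus_\alpha N_\alpha\ot a^{\ot n_\alpha}$ under which
$$
\tau=\gamma\circ\bigoplus_\alpha(1\ot\theta^{\ot n_\alpha}).
$$
Here $\gamma:\bigoplus_\alpha N_\alpha\to N$ is an isomorphism in $\cS\ot\cO_{y_i}$ such that $\gamma^{-1}s_i\gamma=\bigoplus_\alpha(-1)^{n_\alpha}$ modulo $I$.

\item[(M2)] Near each $y_j^\pm$ there is an isomorphism $M\cong\bigoplus_\alpha N_\alpha\ot b^{\ot n_\alpha}\ot(b^*)^{\ot n'_\alpha}$ under which
$$
\tau=\gamma\circ\bigoplus_\alpha\big(1\ot c^{\ot n_\alpha}\ot(c^\vee)^{\ot n'_\alpha}\big).
$$
Here $\gamma:\bigoplus_\alpha N_\alpha\to N$ is an isomorphism in $\cS$ which maps $N_\alpha$ to the part of degree $\pm(n_\alpha-n_\alpha')$ for the $j$-th grading.
\end{enumerate}

{\bf Step 1. Every $X$ has a model.} Let $s=s_i$, and let $s^0\in\End_\cS(N)$ be its constant term. Decompose $N\cong N_0\oplus N_1$ in $\cS$ so that $s^0=(-1)^\alpha$ on $N_\alpha$, and put $n_\alpha=\alpha$. The element $\gamma=(1+ss^0)/2$ has constant term $1$ and satisfies $s\gamma=\gamma s^0$. Any lift of it to $\End_\cS(N)\ot\cO_{y_i}$ is invertible. This gives local data as in (M1). For (M2), let $N_\alpha$ be the graded components of $N$ and choose $n_\alpha,n_\alpha'$ accordingly.

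Now start with $M=N$, $\tau=1$, and treat the chosen points one at a time. At a point $y$, take a neighborhood $U'\subset\Aff$ which contains no other chosen point and over which $\gamma$ is defined and invertible. Over $U'\setminus y$, both the current module $M$ and the direct sum prescribed at $y$ are identified with $N$. Using fact (c) of Subsection \ref{gluing}, glue $M$ over $\PP\setminus y$ to this direct sum over $U'$. The new module satisfies the condition at $y$, and nothing has changed away from $y$.

{\bf Step 2. The category of models.} The tensor product of models of $X$ and $X'$ is a model of $X\ot X'$, and $\be$ is a model of $\be$. If $(M,\tau)$ is a model of $X$, then $(M^*,(\tau^*)^{-1})$ is a model of $X^*$. Indeed, by Remark \ref{pair}, the isomorphism $a\cong a^*$ given by $\beta$ identifies $\theta$ with $(\theta^*)^{-1}$. So the triples $(X,M,\tau)$, with all homomorphisms of $E$-modules as morphisms, form a rigid monoidal category $\cM$. It maps fully faithfully to $\Rep E$.

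Since $o\in U$, there is a monoidal functor $F:\cM\to\cS$ which sends $(X,M,\tau)$ to $N$, and $f:M\to M'$ to the restriction of $\tau'f\tau^{-1}$ to $C$. We will show that
\begin{equation}\label{image}
F(\Hom_E(\be,M))=\Hom(\be,X)
\end{equation}
inside $\widehat H^0(C,N)$. By rigidity, this implies $F(\Hom_E(M,M'))=\Hom(X,X')$ for any two objects of $\cM$. Then $F$ lifts to a full monoidal functor $\cM\to\Ainv(\cS,\bfm,l)$. It is surjective on objects by Step 1, so the proposition will follow.

{\bf Step 3. The inclusion $\supset$ in \eqref{image}.} Let $v\in\Hom(\be,X)$, and lift it to $\tilde v\in N^C$. We claim that the morphism $\tau^{-1}\tilde v:\be\to M$ over $U$ extends over each chosen point.

Consider $y_i$, and let $v_\alpha\in\widehat H^0(C,N_\alpha)\ot\cO_{y_i}$ be the components of $\gamma^{-1}v$. Since $s_iv=v$, we have $v_\alpha\in\widehat H^0(C,N_\alpha)\ot I$ when $n_\alpha$ is odd. For even $d$, the morphism $(\theta^{\ot d})^{-1}$ extends over $y_i$ as a tensor power of $\beta'$. For odd $d$ and $h\in I$, the morphism $h(\theta^{\ot d})^{-1}$ then extends by Lemma \ref{sign}(ii). So all components of $\tau^{-1}\tilde v$ extend over $y_i$.

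At $y_j^\pm$, the components of $\gamma^{-1}v$ vanish unless $n_\alpha=n'_\alpha$. In that case they extend by means of the coevaluation of $b^{\ot n_\alpha}$.

Applying fact (b) of Subsection \ref{gluing} at each point in turn, we extend $\tau^{-1}\tilde v$ to a morphism in the stable category of $E$. Any homomorphism $\phi$ representing it satisfies $F(\phi)=v$.

{\bf Step 4. The inclusion $\subset$ in \eqref{image}.} Let $\phi\in\Hom_E(\be,M)$. The reduced value $[\tau\phi]$ is a regular function on the complement of a finite set in a projective plane. So it is constant, equal to its value $v=F(\phi)$ at $o$.

Consider $y_i$, and let $\phi_\alpha\in H^0_{y_i}(N_\alpha\ot a^{\ot n_\alpha})$ be the components of $\phi$. The components of $\gamma^{-1}v$ are $v_\alpha=[(1\ot\theta^{\ot n_\alpha})\phi_\alpha]$. If $n_\alpha$ is odd, contract all but one of the factors $a$ using $\beta$. By Remark \ref{pair} this does not change $v_\alpha$. So Lemma \ref{sign}(iii) gives $v_\alpha\in\widehat H^0(C,N_\alpha)\ot I$. This means that $s_iv=v$.

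Now consider $y_j^\pm$ and a component with $n_\alpha>n'_\alpha$. Using $n'_\alpha$ evaluation maps, $n_\alpha-n'_\alpha-1$ copies of $c$, and $\iota$, we map $b^{\ot n_\alpha}\ot(b^*)^{\ot n'_\alpha}$ to $a$, compatibly with the identifications with $\be$. By Lemma \ref{sign}(iii), the corresponding component $v_\alpha$ of $\gamma^{-1}v$ vanishes at $y_j^\pm$. It is constant, so it is zero. Thus, for the $j$-th grading, the point $y_j^+$ excludes components of $v$ of positive degree, and $y_j^-$ excludes those of negative degree. Hence $v\in\Hom(\be,X)$.
\end{proof}

\subsection{The case of a normal elementary abelian Sylow subgroup}
For constant involutions, the same construction works in any rank $r\ge 2$ and can be made equivariant.

\begin{proposition}\label{patch2}
Let $E$ have rank $r\ge2$, and let $Q\subset GL(E)$ have order prime to $p$. Then $\Ainv(\Vect,(1,\dots,1),0)\preceq\Rep(Q\ltimes E)$ for any number $n$ of involutions.
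\end{proposition}

\begin{proof}
Put $\Gamma=Q\ltimes E$. The map $\PP\to\PP_\Gamma$ is surjective, and its fibers are the $Q$-orbits. Let $Q_0\subset Q$ be the subgroup of scalars. Then $Q/Q_0$ acts faithfully on $\PP$. Choose $y_1,\dots,y_n\in\Aff$ in distinct free orbits of $Q/Q_0$ which do not contain $o$. Let $\bar y_i$ be their images in $\PP_\Gamma$.

Apply the construction of Lemma \ref{sign} at $y=y_i$ with $m=1$. We first extend it to $Q_0\ltimes E$. Let $\chi:Q_0\to\FF_p^\times$ be the tautological character. Each $\xi_j$ is an eigenvector for $Q_0$, so over $Q_0\ltimes E$ it defines a morphism $\psi[-2]\to\be$ for some character $\psi$ of $Q_0$. Hence $W$ and $w$ can be defined over $Q_0\ltimes E$. After tensoring $W$ with $\chi$, we have $\sigma w=\chi(\sigma)w$ for $\sigma\in Q_0$. Then
$$
\rho(\sigma)\nu\rho(\sigma)^{-1}=\chi(\sigma)\nu,\qquad u(\sigma g\sigma^{-1})=\chi(\sigma)u(g).
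$$
So the operators $\rho(\sigma)$ and \eqref{act} define an action of $Q_0\ltimes E$ on $a$. It preserves $b$, $c$ and $\beta$.

Next apply tensor induction from $Q_0\ltimes E$ to $\Gamma$. This operation is not additive, but it respects compositions and tensor products. So we obtain $\Gamma$-modules $\hat a,\hat b$, maps $\hat\iota:\hat b\to\hat a$ and $\hat c:\hat b\to\be$, and a nondegenerate form $\hat\beta$ with $\hat\beta\circ(\hat\iota\ot\hat\iota)=\hat c\ot\hat c$. Their restrictions to $E$ are the tensor products of the $Q/Q_0$-conjugates of $a,b,\iota,c,\beta$. Hence the cones of $\hat\iota$ and $\hat c$ are supported at $\bar y_i$, and $\hat\theta=\hat c\,\hat\iota^{-1}$ is an isomorphism over $\PP_\Gamma\setminus\bar y_i$. Near $y_i$, each conjugate of $a$ other than $a$ itself is identified with $\be$ by the corresponding conjugate of $\theta$. Thus
\begin{equation}\label{res}
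(\hat a,\hat\theta)|_E\cong(a,\theta)\quad\text{near }y_i.
\end{equation}

Let $X=(N,s_1,\dots,s_n)$ be a vector space with involutions, and let $\Gamma$ act trivially on $N$. Define a model of $X$ to be a $\Gamma$-module $M$ with an isomorphism $\tau:M\to N$ over $\PP_\Gamma\setminus\{\bar y_1,\dots,\bar y_n\}$ which satisfies the following version of (M1) at each $\bar y_i$: the pair $(a,\theta)$ is replaced by $(\hat a,\hat\theta)$, the $N_\alpha$ are vector spaces, and $\gamma$ is an isomorphism of vector spaces. Steps 1--3 of the previous proof apply to these models. In Step 1 we have $s=s^0$. In Step 3 the components $v_\alpha$ with odd $n_\alpha$ now vanish, so only the copairing of $\hat\beta$ is needed.

For Step 4, let $\phi\in\Hom_\Gamma(\be,M)$, and let $f$ be the reduced value of the restriction of $\tau\phi$ to $E$. It is a regular $N$-valued function on the complement of the orbits $Qy_i$ in $\PP$. For trivial coefficients, the reduced value is given by reduction modulo the nilradical of $H^{\rm ev}(E,\kk)$, so $f$ is $Q$-invariant.

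Use \eqref{res} at $y_i$ and contract pairs of factors $a$ by $\beta$. We see that the components of $\gamma^{-1}f$ with even $n_\alpha$ are regular at $y_i$. By Lemma \ref{sign}(iii), those with odd $n_\alpha$ are regular and vanish at $y_i$. By $Q$-invariance, $f$ is regular on all of $\PP$. So it is constant, equal to $F(\phi)$. Its value at $y_i$ is fixed by $s_i$, so $F(\phi)\in\Hom(\be,X)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{final}
Let $P\subset G$ be a Sylow $p$-subgroup and let $E$ be its Frattini quotient. Since $P$ is not cyclic, $E$ has rank at least $2$. By the Schur--Zassenhaus theorem, $P$ has a complement in $N_G(P)$. Let $Q$ be the image of this complement in $GL(E)$. Then $Q\ltimes E$ is a quotient of $N_G(P)$. So Propositions \ref{wreath} and \ref{patch2} give, for any free group $\Phi$ of finite rank,
$$
\Rep\Phi\preceq\Ainv(\Vect,(1,\dots,1),0)\preceq\Rep(Q\ltimes E)\preceq\Rep N_G(P).
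$$
Hence $\Rep H\preceq\Rep N_G(P)$ for every finitely generated group $H$. We apply this to $H=(\ZZ/p)^3$ and use Propositions \ref{wreath} and \ref{patch}. We get, for all $\bfm$ and $l$,
$$
\cA(\cS,\bfm,l)\preceq\Ainv(\cS,\bfm',l)\preceq\Rep\,(\ZZ/p)^3\preceq\Rep N_G(P).
$$
By Proposition \ref{semis}, it follows that $\cD\preceq\Rep N_G(P)$ for every finitely generated semisimple $\cD$ of moderate growth. Since $\Vect\subset\cS$ is full, Lemma \ref{gens} gives $\Rep H\preceq\Rep N_G(P)$ for finite group schemes and reductive groups $H$.

By Lemma \ref{subq}(ii), the categories $\overline{\cD}=\cD$ and $\overline{\Rep H}$ are tensor subcategories of $\overline{\Rep N_G(P)}$, which is $\overline{\Rep G}$ by Theorem \ref{eo}. Finally, the ``only if'' part of (i) holds because $\overline{\Rep G}$ has moderate growth. \qed

\section{Applications}

\subsection{Objects of finite type and invertible objects}
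Following \cite[Section 7]{EO}, a $G$-module $M$ is said to be {\it of finite type} if $\overline M$ generates a fusion category.

\begin{corollary}\label{dich}
Let $p$ be odd and let $G$ be a finite group. Then the following conditions are equivalent:

(i) the Sylow $p$-subgroups of $G$ are not cyclic;

(ii) $\overline{\Rep G}$ is not a fusion category;

(iii) every symmetric fusion category over $\kk$ is equivalent to the category generated by $\overline M$ for some $G$-module $M$ of finite type;

(iv) each of the categories $\overline{\Rep G}$ and $\overline{\Rep\,(\ZZ/p)^2}$ is equivalent to a tensor subcategory of the other.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, (i) implies (iii) and (iv), and each of these implies (ii). If the Sylow $p$-subgroups are cyclic, then $G$ has only finitely many indecomposable modules. So (ii) implies (i).
\end{proof}

A module is called {\it negligible} if all its indecomposable summands have dimension divisible by $p$.

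\begin{corollary}\label{order}
Let $p$ be odd and let $P$ be a non-cyclic $p$-group. For every $n\ge1$ there is an indecomposable $P$-module $M$ such that $M\ot M^*$ is the direct sum of $\kk$ and a negligible module, and $\kk$ is a direct summand of $M^{\ot j}$ if and only if $n$ divides $j$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main}(i) to the category of $\ZZ/n$-graded vector spaces. Let $\overline M$ be the image of the one-dimensional space of degree $1$.
\end{proof}

\subsection{Benson's conjecture in characteristic $3$}
Let $p=3$ and let $M$ be an indecomposable module of dimension prime to $3$ over a finite $3$-group. Benson conjectured that $M\ot M$ has a direct summand $M'$ such that $M'\ot M'^*$ is the direct sum of $\kk$ and a negligible module; see \cite{B2} and \cite[Subsection 5.2.3]{EK}.

\begin{corollary}\label{benson}
This conjecture is false for every non-cyclic $3$-group $P$, in particular for $\ZZ/3\times\ZZ/3$.
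\end{corollary}

\begin{proof}
Let $H$ be the Heisenberg group of order $125$, so that $\Rep H$ is semisimple. Let $V$ be a $5$-dimensional irreducible representation of $H$. The center of $H$ acts on $V\ot V$ by a nontrivial character, so $V\ot V$ has no one-dimensional summands. Embed $\Rep H$ into $\overline{\Rep P}$ by Theorem \ref{main}, and let $M$ be the indecomposable module with $\overline M=V$. Then $\dim_\kk M\equiv5$ modulo $3$. A summand $M'$ as in the conjecture would give an invertible summand $\overline{M'}$ of $V\ot V$, which is impossible.
\end{proof}

\begin{remark}
1. Theorem \ref{main} does not extend to $p=2$. Indeed, in characteristic $2$ the category $\overline{\Rep\,(\ZZ/2)^2}$ is that of $\ZZ$-graded vector spaces \cite[Example 2.7(4)]{EO}. Benson conjectures that $\overline{\Rep P}$ is pointed for every $2$-group $P$, see \cite{B2} and \cite[Conjecture 8.20]{CEO1}. Our construction divides by $2$, both in \eqref{act} and in diagonalizing involutions, and it does not decide this conjecture.

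2. Some restriction on size is needed in Theorem \ref{main}(i), since $\overline{\Rep G}$ has at most $|\kk|$ simple objects up to isomorphism.

3. A classification of semisimple symmetric tensor categories of moderate growth is conjectured in \cite[Section 4]{CEO2}. We have not used it. By Theorem \ref{main}, any finitely generated counterexample to it would already occur in $\overline{\Rep\,(\ZZ/p)^2}$.
\end{remark}

\end{document}
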